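\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cc}{cc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\def\R{\mathbb R}
\def\n{\vec n}
\def\Om{\Omega}
\def\cOm{\overline\Omega}
\def\pl{\partial}
\def\na{\nabla}
\def\si{\sigma}
\def\lam{\lambda}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\H{\mathcal H}
\def\K{\mathcal K}
\def\U{\mathcal U}
\def\V{\mathcal V}
\def\X{\mathcal X}
\def\Y{\mathcal Y}

\title{Linear Strain Tensors on Surfaces of Arbitrary Type\\ and Asymptotic Theories for Generic Thin Shells}
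\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
{\bf Abstract}\quad We study the linear strain equations with no assumption on the sign of the Gaussian curvature or on the topology of the surface. Their solvability is derived from conditions on the flow of asymptotic curves and on self-stresses. We then prove that, for a $C^\infty$ open and dense set of middle surfaces with boundary, the $\Gamma$-limit of nonlinear elasticity at the energy scale $h^\beta$ is the linear bending energy for every $\beta>3$, where $h$ is the thickness. If such a surface traps no asymptotic curve, the same is true for every $\beta>2$. A band of revolution shows that the exponent $3$ cannot be lowered under our hypotheses.
\end{quote}

\section{Introduction and main results}

Let $M\subset\R^3$ be a smooth ($C^\infty$) oriented surface with unit normal $\n$, metric $g$, connection $D$, second fundamental form $\Pi=\na\n$ and Gaussian curvature $\kappa$. The middle surface of the shell is a connected open set $\Om\subset M$ with compact closure and nonempty smooth boundary. We take $M$ closed and connected. This is no restriction, since $\cOm$ lies on the rounded boundary of a thin one-sided neighbourhood of a slightly larger region. For a displacement $y=W+w\n$ with $W$ tangent, the linear strain equations are
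\begin{equation}\label{strain}
\sym\na y:=\sym DW+w\Pi=U\quad\text{in }\Om .
\end{equation}
The space of infinitesimal isometries is $\V=\{V\in H^2(\Om,\R^3):\sym\na V=0\}$.

The $\Gamma$-limit for shells of thickness $h$ and energy $h^\beta$ is known for arbitrary $\Om$ when $\beta=2$ \cite{FJMM} and when $\beta\ge4$ \cite{LMP1}. For $2<\beta<4$ it depends on the solvability of (\ref{strain}), whose type changes with the sign of $\kappa$. It has been found for plates \cite{FJM2}, elliptic surfaces \cite{LMP2}, developable surfaces \cite{HLP} and, by Yao \cite{Yao}, for noncharacteristic hyperbolic regions. Chen and Yao treated hyperbolic regions that degenerate on the boundary \cite{CY1} and annuli on which $\kappa$ changes sign across one noncharacteristic closed curve \cite{CY2}. The problem for general surfaces was raised by Lewicka and Pakzad \cite{LP}, who conjectured a hierarchy of nonlinear constraints below $\beta=4$; see also \cite{QY}. A general surface has cusps of the Gauss map, closed asymptotic curves and asymptotic curves that never reach the boundary. These features survive perturbation, and the regions just listed were chosen to avoid them.

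Our main result, Theorem \ref{main}, identifies the $\Gamma$-limit of a generic shell for all $\beta>3$. We first describe the hypotheses which turn out to be generic.

Let $Q$ be the rotation by $\pi/2$ in $T_xM\simeq T_x^*M$, and set
\[
p(x,\xi)=\Pi(Q\xi,Q\xi),\qquad \C=\{p=0\}\subset T^*M\setminus0,\qquad X=|\xi|^{-1}H_p,
\]
where $H_p$ is the Hamilton field of $p$. The orbits $(x(t),\xi(t))$ of $X$ in $\C$ are the {\it bicharacteristics}. They project to the asymptotic curves, continued through their cusps on $\{\kappa=0\}$. A bicharacteristic is {\it trapped} if $x(t)\in\cOm$ for all $t\in\R$.

\begin{dfn}
The region $\Om$ satisfies $(T_+)$ if, along every trapped bicharacteristic, $|\xi(t)|\to\infty$ as $t\to+\infty$ or as $t\to-\infty$. It satisfies $(T_-)$ if the same holds with $|\xi(t)|\to0$. It is {\it nontrapping} if $dp\ne0$ on $\C$ over $\cOm$ and the only trapped bicharacteristics are finitely many rays $\{(x,c\xi):c>0\}$.
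\end{dfn}

On such a ray $|\xi(t)|$ is a nonconstant exponential, so a nontrapping region satisfies both $(T_+)$ and $(T_-)$. A {\it self-stress} is a symmetric tensor distribution $\si$ on $M$ with
\[
\supp\si\subset\cOm,\qquad \dv\si=0,\qquad\<\Pi,\si\>=0.
\]
``No self-stress'' will mean no nonzero one. We also use the condition
\begin{itemize}
\item[$(N)$] $\Pi\neq0$ on $\cOm$, and $\Pi(\tau,\tau)\ne0$ for the tangent $\tau$ of $\pl\Om$ at boundary points where $\kappa=0$.
\end{itemize}

(i) Elliptic regions are nontrapping. So are the regions of \cite{Yao} and \cite{CY2}, where the asymptotic curves cross a family of coordinate curves transversally.

(ii) On the graph of $(x_2^2+x_1^2x_2)/2$ the curvature changes sign, and the origin is a cusp of the Gauss map. The asymptotic slopes $m$ satisfy $x_2+2x_1m+m^2=0$, and up to a time change the flow is $\dot x_1=2x_1+2m$, $\dot m=-3m$. Hence every bounded region is nontrapping. It has no self-stress, by Proposition \ref{analytic}.

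(iii) In cylindrical coordinates, consider the band
\begin{equation}\label{band}
\Om_*=\{x_3=(\rho-1)^2/2,\ 3/4<\rho<5/4\}.
\end{equation}
The circle $\rho=1$ carries trapped bicharacteristics, but we shall see that $(T_+)$ holds.

\begin{thm}\label{solv}
Assume one of the following.

$(a)$ $\Om$ satisfies $(T_+)$ and has no smooth self-stress.

$(b)$ $\Om$ satisfies $(T_-)$ and has no self-stress.

\noindent Let $t<1/2$ in case $(a)$ and $t>1/2$ in case $(b)$. Then for every $U\in H^{t+1}(\Om)$ equation $(\ref{strain})$ has a solution with
$\|W\|_{H^{t+1}(\Om)}+\|w\|_{H^t(\Om)}\le C\|U\|_{H^{t+1}(\Om)}$.
\end{thm}

\begin{thm}\label{match}
Assume $(b)$ and let $m\ge2$. Then $\V\cap H^{2m+2}$ is dense in $\V$. For each $V\in\V\cap H^{2m+2}$ there are $w_\e$, bounded in $C^2(\cOm)$, such that ${\rm id}+\e V+\e^2w_\e$ changes the metric by $O(\e^{m+1})$ in $L^\infty$.
\end{thm}

Fix a compact connected oriented surface $S$ with nonempty boundary. Let ${\rm Emb}(S)$ be the space of its smooth embeddings $r$ in $\R^3$, with the $C^\infty$ topology, and write $\cOm=r(S)$.

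\begin{thm}\label{gen}
There is an open and dense set $\mathcal G\subset{\rm Emb}(S)$ whose elements satisfy $(N)$ and $(a)$, and whose nontrapping elements also satisfy $(b)$.
\end{thm}

{\bf Application to elasticity of thin shells.}\quad Put $\Om_h=\{x+t\n(x):x\in\Om,\ |t|<h/2\}$ and
\[
E_h(u)=\frac1h\int_{\Om_h}\mathcal W(\na u)\,dz,\qquad u\in H^1(\Om_h,\R^3).
\]
The density $\mathcal W$ is frame indifferent, vanishes on $SO(3)$, is $C^2$ near $SO(3)$, and satisfies $\mathcal W\ge c\,{\rm dist}^2(\cdot,SO(3))$. Let $\mathcal Q_3=D^2\mathcal W({\rm Id})$, and let $\mathcal Q_2(x,F_{\tan})$ be the minimum of $\mathcal Q_3$ over the matrices with tangential part $F_{\tan}$. For $V\in\V$ let $A$ be the skew matrix field with $\na_\tau V=A\tau$ for tangent $\tau$. The linear bending energy is
\[
I(V)=\frac1{24}\int_\Om\mathcal Q_2\big(x,(\na(A\n)-A\na\n)_{\tan}\big)\,dg.
\]
Throughout, $\beta>2$ and $\e=h^{\beta/2-1}$. Compactness and the lower bound hold for every $\Om$.

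\begin{thm}[\cite{LMP1,LMP2}]\label{lower}
Let $E_h(u_h)\le Ch^\beta$. There are $Q_h\in SO(3)$ and $c_h\in\R^3$ such that, along a subsequence, the maps $\tilde u_h(x+t\n)=Q_hu_h(x+th\n/h_0)-c_h$ on a fixed shell $\Om_{h_0}$ satisfy the following.

$(i)$ $\tilde u_h$ converges in $H^1$ to the projection $x+t\n\mapsto x$.

$(ii)$ $(\e h_0)^{-1}\int_{-h_0/2}^{h_0/2}[\tilde u_h(x+t\n)-x]\,dt$ converges in $H^1(\Om)$ to some $V\in\V$.

$(iii)$ $\liminf h^{-\beta}E_h(u_h)\ge I(V)$.
\end{thm}

A {\it recovery sequence} for $V$ is a family $u_h$, $h\to0$, with $(i)$, $(ii)$ and $h^{-\beta}E_h(u_h)\to I(V)$. The $\Gamma$-limit of $h^{-\beta}E_h$ is $I$ exactly when every $V\in\V$ has one.

\begin{thm}\label{upper}
Under $(N)$ and $(a)$, every $V\in\V$ has a recovery sequence for every $\beta>3$. Under $(b)$, every $V\in\V$ has one for every $\beta>2$.
\end{thm}

Together with Theorem \ref{gen}, this gives the main result.

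\begin{thm}\label{main}
For every middle surface in the open and dense set $\mathcal G$ and every $\beta>3$, the $\Gamma$-limit of $h^{-\beta}E_h$ is the linear bending energy $I$ on the whole space $\V$. If the surface is also nontrapping, this holds for every $\beta>2$.
\end{thm}

\begin{thm}\label{sharp}
The band $\Om_*$ satisfies $(N)$ and $(a)$. It has a smooth $V\in\V$ with no recovery sequence for any $\beta\in(2,3]$. Thus its $\Gamma$-limit is $I$ if and only if $\beta>3$.
\end{thm}

\begin{rem}\rm
Theorem \ref{sharp} shows that the first part of Theorem \ref{upper} is optimal. The band is not generic, however, and we do not determine the $\Gamma$-limit for generic trapping surfaces when $2<\beta\le3$.
\end{rem}

Under $(a)$ we have neither density of smooth isometries nor smooth solvability, so the method of \cite{LMP2,HLP,Yao} is not available. We correct $V\in H^2$ directly, using a quadratic estimate that holds across $\{\kappa=0\}$ and up to $\pl\Om$. The corrector lies just below $H^{1/2}$. Cutting it off at frequency $\lam$ produces a stretching strain $\e^2\lam^{-3/2}$ and a bending strain $\e^2h\lam^{3/2}$. Both can be made $o(\e h)$ when $\e\ll h^{1/2}$, that is, when $\beta>3$.

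Several of the tools are borrowed. Solvability in the absence of trapping goes back to \cite{DH}. Homogeneous escape functions for Morse--Smale flows on a characteristic surface come from the theory of internal waves \cite{CS,C}; see also \cite{DZ}. We construct them by a duality argument in the manner of \cite{Su}. Structurally stable nets of asymptotic curves were studied in \cite{GGS}. Our density proof follows Peixoto's scheme \cite{Pe,PM}, and the new point is to realize his perturbations by perturbations of the surface. Behind Theorem \ref{sharp} are the second order rigidity of plane troughs \cite{Re} and the layer of width $h^{1/3}$ in toroidal shells \cite{Cl}.

The paper proceeds as follows. Section 2 proves a priori estimates for the adjoint of (\ref{strain}). Section 3 proves the quadratic estimate and builds the correctors. Section 4 shows that the hypotheses are generic. Section 5 proves the theorems stated above.

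\section{Linear Strain Equations}

We write $\|\cdot\|_s$ for the norm of $H^s(M)$. The space $H^s(\Om)$ consists of restrictions, and its dual consists of the elements of $H^{-s}(M)$ supported in $\cOm$. Let $Q^*T=T(Q\cdot,Q\cdot)$ be the cofactor of a symmetric tensor $T$, and put
\[
Pu=\<D^2u,Q^*\Pi\>,\qquad \K U=\dv\dv Q^*U .
\]
The Codazzi equations say that $\dv Q^*\Pi=0$. Hence $P$ is symmetric on $L^2(M)$. Its principal symbol is $-p$. In a chart, the principal part of $\K$ is a positive multiple of
$\cc U=\pl_2^2U_{11}-2\pl_1\pl_2U_{12}+\pl_1^2U_{22}$, which annihilates Euclidean symmetric gradients. Therefore
\begin{equation}\label{gauss}
\K(\sym\na y)=Pw+\mathcal RW,\qquad \mathcal R\text{ a differential operator of order at most }2.
\end{equation}
The adjoint of (\ref{strain}) is $\si\mapsto(-\dv\si,\<\Pi,\si\>)$, and we set
\[
N_s(\si)=\|\dv\si\|_{s-2}+\|\<\Pi,\si\>\|_{s-1}.
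\]

To reduce the adjoint to a scalar equation, define the stress function $u$ of $\si$ and a remainder $\tau$ by
\begin{equation}\label{airy}
u=(\Delta-1)^{-1}\tr\si,\qquad \tau=\si-Q^*D^2u .
\end{equation}
Then $\tr\tau=-u$ and $\dv\tau=\dv\si+\kappa Du$. The divergence is elliptic on trace-free symmetric tensors, so for every $s$
\begin{equation}\label{tau}
Pu=\<\Pi,\si-\tau\>,\qquad \|\tau\|_{s-1}\le C(\|\dv\si\|_{s-2}+\|\si\|_{s-3}).
\end{equation}

\begin{lem}\label{escape}
Let $\pm m>0$. Condition $(T_\pm)$ holds if and only if there is a real $G\in C^\infty(T^*M\setminus0)$, positively homogeneous of degree $m$, with $XG>0$ on $\C$ over $\cOm$. In particular $(T_\pm)$ is an open condition.
\end{lem}

\begin{proof}
Suppose $G$ exists. Along a trapped bicharacteristic, $XG\ge c|\xi|^m\ge c'|G|$. Thus $G\neq0$ at some time, and $|G|$ grows exponentially in one time direction. Hence so does $|\xi|^m$.

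Suppose no $G$ exists. By the Hahn--Banach theorem there is a probability measure $\nu_0$ on $\C\cap\{|\xi|=1,\ x\in\cOm\}$ with $\int XG\,d\nu_0=0$ for all $G$ of degree $m$. Put $\nu=\nu_0\otimes\rho^{-m-1}d\rho$, where $\rho=|\xi|$. For $F\in C_c^\infty(T^*M\setminus0)$, take $G(x,\xi)=\int_0^\infty F(x,\rho\xi)\rho^{-m-1}d\rho$. Since $X$ commutes with dilations, $\int XF\,d\nu=0$. Thus $\nu$ is invariant, and its support consists of trapped bicharacteristics. By Fatou's lemma, the set where $|\xi(t)|^m\to\infty$ as $t\to+\infty$ has measure at most $\nu\{|\xi|^m>R\}=(|m|R)^{-1}$ for every $R$. So it is null, and the same holds for $t\to-\infty$. Hence $(T_\pm)$ fails.
\end{proof}

Put $J_+=(1/2,\infty)$ and $J_-=(-\infty,1/2)$.

\begin{pro}\label{apriori}
Assume $(T_\pm)$ and let $s_0\le s$ belong to $J_\pm$. If $\si\in H^{s_0-2}$ is supported in $\cOm$ and $N_s(\si)<\infty$, then $\si\in H^{s-2}$ and
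\begin{equation}\label{est}
\|\si\|_{s-2}\le C\big(N_s(\si)+\|\si\|_{s-3}\big).
\end{equation}
For each $s$ the constant is uniform under small perturbations of the surface.
\end{pro}

\begin{proof}
{\bf Step 1.} Take $G$ of degree $m=2s-1$. Let $\chi\in C^\infty(M)$ vanish near $\cOm$ and equal $1$ outside a small neighbourhood of $\cOm$. For large $C$,
\[
H_pG+Cp^2|\xi|^{2s-4}+C\chi^2|\xi|^{2s}\ge c|\xi|^{2s}\quad\text{on }T^*M\setminus0.
\]
Let $\hat G$ be a symmetric pseudodifferential operator with principal symbol $G$. Since $P$ is symmetric, $|([P,\hat G]u,u)|\le C\|Pu\|_{s-1}\|u\|_s$. G\aa rding's inequality and interpolation give
\begin{equation}\label{scalar}
\|u\|_s\le C(\|Pu\|_{s-1}+\|\chi u\|_s+\|u\|_{s-1}).
\end{equation}
By Friedrichs' lemma this holds whenever $u\in H^s$ and $Pu\in H^{s-1}$. The symbol inequality is stable under small changes of the surface, and under replacing $G$ by $|\xi|^{m'-m}G$ for $m'$ near $m$. So $C$ is locally uniform in the surface and in $s\in J_\pm$.

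{\bf Step 2.} Let $u\in H^{s-\eta}$ be smooth outside $\cOm$, with $Pu\in H^{s-1}$ and $0<\eta\le1$. Put $\Lambda_\delta=(1-\delta\Delta)^{-\eta/2}$ for $0<\delta\le1$. The operators $[P,\Lambda_\delta]\Lambda_\delta^{-1}$ form a bounded family of order one, with principal symbols $\pm\frac{i\eta}2H_p\log(1+\delta|\xi|^2)$. Hence
\[
\|P\Lambda_\delta u\|_{s-1}\le C\eta\|\Lambda_\delta u\|_s+C(\|Pu\|_{s-1}+\|u\|_{s-1}).
\]
Apply (\ref{scalar}) to $\Lambda_\delta u$. For small $\eta$ the first term is absorbed, and letting $\delta\to0$ gives $u\in H^s$. The admissible $\eta$ is locally uniform in $s$.

{\bf Step 3.} The stress function of $\si$ is smooth outside $\cOm$, and $\|\chi u\|_s\le C\|\si\|_{s-3}$. By (\ref{tau}) and Step 2, we raise the regularity of $u$ and $\si$ from $s_0$ to $s$ in finitely many steps. Then (\ref{tau}) and (\ref{scalar}) give (\ref{est}).
\end{proof}

Let $\mathcal S_+$ be the space of smooth self-stresses and $\mathcal S_-$ the space of all self-stresses. Under $(T_\pm)$, the proposition shows that $\mathcal S_\pm$ is the space of self-stresses in $H^{s-2}$, for any $s\in J_\pm$. By (\ref{est}) and Rellich's theorem, its dimension is finite and upper semicontinuous with respect to the surface. The same compactness argument gives, for $\si$ as in the proposition,
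\begin{equation}\label{est2}
\|\si\|_{s-2}\le CN_s(\si)\qquad\text{if }\mathcal S_\pm=0,\quad s\in J_\pm .
\end{equation}
Under $(T_+)$ alone, this inequality holds for $s\ge2$ and $\si$ orthogonal to $\mathcal S_+$ in $L^2$.

We shall also need smoothing operators. Fix $n\ge4$ and a partition of unity by charts in which $\pl\Om$ is straight. Define $S_\lam$, $\lam\ge1$, on tensor fields by convolving the components of each piece with $\lam^2\eta(\lam\,\cdot)$. Here $\eta\in C_c^\infty$ has small support, integral one and vanishing moments of orders $1,\dots,n$. In boundary charts we take $\eta$ supported in an open half-plane, so that $S_\lam u|_\Om$ depends only on $u|_\Om$. For a displacement put $S_\lam y=S_\lam W+(S_\lam w)\n$.

The families $\lam^{-j}S_\lam$ $(j\ge0)$ and $\lam^j(S_\lam-1)$ $(0\le j\le n)$ are bounded families of pseudodifferential operators of orders $-j$ and $j$, with scalar principal symbols. Therefore, in the Sobolev norms of $\Om$, and for any differential operator $L$ of order $d$,
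\begin{equation}\label{smooth}
\begin{aligned}
\|S_\lam u\|_{H^{t'}}&\le C\lam^{t'-t}\|u\|_{H^t}&&(t'\ge t),\\
\|u-S_\lam u\|_{H^{t'}}&\le C\lam^{t'-t}\|u\|_{H^t}&&(t-n\le t'\le t),\\
\|[L,S_\lam]u\|_{H^{t'+1-d}}&\le C\lam^{t'-t}\|u\|_{H^t}&&(t'\ge t-n).
\end{aligned}
\end{equation}
For fixed $u$ and $t-n<t'\le t$, the last two bounds improve to $o(\lam^{t'-t})$, by density of smooth fields.

Let $V=W+w\n\in\V$. Then $\sym DW=-w\Pi\in H^2$. The second derivatives of $W$ are combinations of first derivatives of $\sym DW$ and lower order terms, so $W\in H^3(\Om)$. Since $\sym\na S_\lam V=[\sym D,S_\lam]W+[\Pi,S_\lam]w$, we obtain
\begin{equation}\label{SV}
\|\sym\na S_\lam V\|_{L^2(\Om)}=o(\lam^{-3}),\qquad \|\sym\na S_\lam V\|_{H^3(\Om)}=o(1).
\end{equation}

\section{Quadratic Estimates for Normal Equations}

In this section $(N)$ is assumed and function spaces are over $\Om$. Put $\kappa_+=\max(\kappa,0)$. The norm of $f$ in $Z_1+\kappa_+Z_2$ is the infimum of $\|f_1\|_{Z_1}+\|f_2\|_{Z_2}$ over all decompositions $f=f_1+\kappa_+f_2$. Define
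\begin{align*}
\|y\|_\X&=\|W\|_{H^3}+\|w\|_{H^2}+\|Pw\|_{H^1+\kappa_+L^2},\\
\|U\|_\Y&=\|U\|_{W^{1,4/3}}+\|\K U\|_{L^{4/3}+\kappa_+L^1},
\end{align*}
and $\B(y,y')=\sym(\na^Ty\,\na y')$.

We use two normal forms of $P$. Where $\kappa<0$, its principal part in asymptotic coordinates is a nonvanishing multiple of $\pl_1\pl_2$. Near a point of $\cOm$ with $\kappa=0$, choose a line field on which $\Pi\neq0$, tangent to $\pl\Om$ if the point is on the boundary. Take it as the direction of $\pl_2$, and its $\Pi$-orthogonal line field as the direction of $\pl_1$. The principal part is then a nonvanishing multiple of
\begin{equation}\label{normal}
\pl_1^2+k\,\pl_2^2,\qquad k=\Pi_{11}/\Pi_{22}=\kappa\det g/\Pi_{22}^2,
\end{equation}
and the boundary, if present, is $\{x_1=0\}$.

\subsection{The quadratic term}

\begin{lem}\label{det}
For $w\in C^\infty(\cOm)$,
\[
\|\det D^2w\|_{L^{4/3}+\kappa_+L^1}\le C\big(\|w\|_{H^2}+\|Pw\|_{H^1+\kappa_+L^2}\big)^2 .
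\]
\end{lem}

\begin{proof}
Normalize the bracket to be $1$. It suffices to work near each point of $\cOm$. Since $H^1\subset L^4$ and $L^4\cdot L^2\subset L^{4/3}$, we may replace $D^2$ by the coordinate Hessian $\pl^2$, and $P$ by its principal part. Near a point with $\kappa>0$ the $L^1$ bound suffices.

{\bf Step 1. Points with $\kappa<0$.} In asymptotic coordinates $w_{12}$ is bounded in $H^1$. Thus $\pl_2w_{11}$ and $\pl_1w_{22}$ are bounded in $L^2$, and we must bound $w_{11}w_{22}$ in $L^{4/3}$. After permuting, reflecting and scaling the coordinates, we work in $\{|x_1|<1,\ \zeta(x_1)<x_2<1\}\subset\Om$, with $\zeta$ smooth and $|\zeta|\le1/2$. The estimate is needed only for $|x_1|<1/2$.

Integration along vertical segments gives $|w_{11}|\le f(x_1)$ with $\|f\|_{L^2}\le C$. On a horizontal chord $c$ of length $\ell_c$ we have $w_{22}^2\le Ce_c/\ell_c$, where $e_c=\int_c(w_{22}^2+|\pl_1w_{22}|^2)$. Hence $\int_c|w_{11}w_{22}|^{4/3}\le Ce_c^{2/3}\ell_c^{-1/3}$. By H\"older's inequality it remains to bound $\int\sum_c\ell_c^{-1}dx_2$, where the sum is over the chords at height $x_2$ which meet $\{|x_1|<1/2\}$.

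At each height at most four chords have $\ell_c\ge1/2$. The others have both ends on the graph of $\zeta$, so $|\zeta'|\le C\ell_c$ at the left end, by Rolle's theorem. Parametrize them by the abscissa of that end. By the area formula they contribute at most $\int|\zeta'|\ell_c^{-1}dx_1\le C$.

{\bf Step 2. A decomposition near a point with $\kappa=0$.} Use (\ref{normal}), scaled so that the estimate is needed on $R_0=(0,1)^2$, the function $k$ has a zero in $\overline{R_0}$, and $(0,1)\times(-1,2)\subset\Om$. We have
\[
w_{11}+kw_{22}=\gamma+k_+\gamma',\qquad\|\gamma\|_{H^1}+\|\gamma'\|_{L^2}\le C.
\]
Put $a=w_{12}$ and $b=w_{22}$. Then $-\det\pl^2w=a^2+kb^2-\gamma b-k_+\gamma'b$, so only $a^2+kb^2$ needs an estimate. Moreover,
\begin{equation}\label{ab}
\pl_2a=\pl_1b,\qquad\pl_1a=\pl_2(k_+\gamma'-kb)+\pl_2\gamma .
\end{equation}
Write $E(R)=\int_R(b^2+\gamma'^2+|\pl_2\gamma|^2)$, and let $a_R$ be the mean of $a$ on $R$.

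For $j\ge0$, tile $R_0$ by boxes of size $\rho\times\rho^{3/2}$, where $\rho=4^{-j}$. These tilings are nested. Let $R^*$ be the box $R$ tripled in the $x_2$ direction, and let $L\ge1$ be a Lipschitz constant of $k$. Subdivide successively, starting from $R_0$, and {\it stop} at a box as soon as $\sup_R|k|>10L\rho$. On every box that is reached, $|k|\le C\rho$ on $R^*$. On a stopping box, $k$ has one sign on $R^*$ and $|k|\ge\rho$ there. Outside the stopping boxes $k=0$ almost everywhere.

Rescale a box that is reached to unit size. Ne\v cas' inequality $\|a-a_R\|_{L^2}\le C\|\na a\|_{H^{-1}}$ and (\ref{ab}) give
\begin{equation}\label{necas}
\int_R|a-a_R|^2\le C\rho E(R),\qquad\int_{R^*}|a-a_R|^2\le C\rho E(R^*).
\end{equation}
Let $\bar a=a_R$ on each stopping box $R$, and $\bar a=a$ elsewhere. Then $\bar a=a_{R_0}+\sum_jd_j$, where $d_j=a_{R'}-a_R$ on the children $R'$ of each subdivided box $R$ of generation $j$, and $d_j=0$ elsewhere. By (\ref{necas}), $\|d_j\|_{L^2}\le C\rho^{1/2}$. Since $d_j$ is constant on boxes of area $\rho^{5/2}/32$, it follows that $\|d_j\|_{L^{8/3}}\le C\rho^{1/2-5/16}$. Thus $\|\bar a\|_{L^{8/3}}\le C$.

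On a stopping box,
\[
\|a_R(a-a_R)\|_{L^{4/3}(R)}\le C|a_R||R|^{1/4}\rho^{1/2}E(R)^{1/2}\le C\|\bar a\|_{L^{8/3}(R)}E(R)^{1/2}.
\]
The $4/3$ powers of these quantities are summable, by the Cauchy--Schwarz inequality. So $\bar a^2$ and $\bar a(a-\bar a)$ are bounded in $L^{4/3}$. What remains is $q=(a-a_R)^2+kb^2$ on the stopping boxes.

{\bf Step 3. The stopping boxes.} If $k>0$ on $R$, then $\int_R|q|/k\le CE(R)$ by (\ref{necas}). These boxes give a bounded element of $\kappa_+L^1$.

If $k<0$ on $R$, put $c=\sqrt{-k}$ and $\alpha_\pm=a-a_R\pm cb$, so that $q=\alpha_+\alpha_-$. By (\ref{ab}), on $R^*$,
\[
|(\pl_1\mp c\,\pl_2)\alpha_\pm|\le C\rho^{-1/2}|b|+|\pl_2\gamma| .
\]
Rescale $R$ to the unit square. The speeds become $\pm c\rho^{-1/2}$, which are bounded away from zero and uniformly Lipschitz. The squared $L^2$ norms of $\alpha_\pm$ and of the rescaled right hand sides are at most $C\rho E(R^*)/|R|$.

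Cover the square by a bounded number of small pieces on which the characteristic coordinates $(z_+,z_-)$ are uniformly bi-Lipschitz, and from which characteristics of a fixed length run inside the rescaled $R^*$. Integration along them gives $|\alpha_\pm|\le f_\pm(z_\pm)$ with $\|f_\pm\|^2_{L^2}\le C\rho E(R^*)/|R|$. Hence the rescaled $q$ has $L^2$ norm at most $C\rho E(R^*)/|R|$. In the original variables,
\[
\|q\|_{L^{4/3}(R)}\le C\rho|R|^{-1/4}E(R^*)=C\rho^{3/8}E(R^*).
\]
The boxes $R^*$ of one generation have bounded overlap. Summing within each generation, and then over $j$, finishes the proof.
\end{proof}

\begin{pro}\label{bil}
For $y,y'\in C^\infty(\cOm,\R^3)$, we have $\|\B(y,y')\|_\Y\le C\|y\|_\X\|y'\|_\X$.
\end{pro}

\begin{proof}
By polarization we may take $y=y'$. The $W^{1,4/3}$ bound follows from $H^1\subset L^4$. In a chart,
\[
\cc\B(y,y)=-2(\<\pl_1^2y,\pl_2^2y\>-|\pl_1\pl_2y|^2),\qquad
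\|\pl^2y-(\pl^2w)\n\|_{L^4}\le C\|y\|_\X .
\]
Now apply Lemma \ref{det}.
\end{proof}

\subsection{Correctors}

\begin{lem}\label{sup}
For $\phi\in C^\infty(M)$, we have $\sup_\Om\kappa_+|\phi|\le C(\|\phi\|_{1/2}+\|P\phi\|_{-1/2})$.
\end{lem}

\begin{proof}
Normalize the bracket to be $1$. Near points with $\kappa>0$, use interior elliptic regularity and $H^{3/2}\subset L^\infty$. Near a point with $\kappa=0$, the function $f=\phi_{11}+k\phi_{22}$ is bounded in $H^{-1/2}$, and $\phi$ is bounded in $L^4$.

Let $k(x)=\rho>0$. Rescale to unit size the box $R$ centred at $x$ with sides $c\rho$ and $c\rho^{3/2}$, where $c$ is small and fixed. Denote rescaled functions by hats. The equation becomes uniformly elliptic, with uniformly smooth coefficients and right hand side $c^2\rho^2\hat f$. Test functions on $R$ satisfy $\|\psi\|_{H^{1/2}}\le C|R|^{1/2}\rho^{-3/4}\|\hat\psi\|_{H^{1/2}}$. By duality, the local $H^{-1/2}$ norm of $\hat f$ is at most $C|R|^{-1/2}\rho^{-3/4}\le C\rho^{-2}$. Also $\|\hat\phi\|_{L^4}\le C\rho^{-5/8}$. The interior estimate gives $|\phi(x)|\le C(1+\rho^{-5/8})$, which is more than we need.
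\end{proof}

\begin{pro}\label{corr}
Assume $(N)$ and $(a)$, and let $0<\delta<1/2$. For $U\in C^\infty(\cOm)$ and $\lam\ge1$ there is $y\in C^\infty(\cOm,\R^3)$ with
\begin{gather*}
\|y\|_\X\le C\lam^{3/2+\delta}\|U\|_\Y,\qquad\|y\|_{C^l}\le C_l\lam^{l+1}\|U\|_\Y\quad(l\ge0),\\
\|\sym\na y-S_\lam U\|_{L^2}\le C\lam^{-3/2+\delta}\|U\|_\Y .
\end{gather*}
\end{pro}

\begin{proof}
Let $\|U\|_\Y=1$.

{\bf Step 1.} We claim that
\begin{equation}\label{pair}
\Big|\int_\Om\<U,\si\>\,dg\Big|\le C\big(\|\si\|_{-3/2}+N_{1/2}(\si)\big)\qquad\text{for }\si\in C_c^\infty(\Om).
\end{equation}
The right hand side is stable under cutoffs. So we may assume that $\si$ is supported in a coordinate rectangle $R\subset\Om$, possibly with one side on $\pl\Om$, and that the bracket equals $1$. Absorb $\sqrt{\det g}$ into $\si^{ij}$ and use Euclidean operations. The Euclidean divergence of $\si$ is bounded in $H^{-3/2}$.

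Let $\vartheta$ and $\phi$ be the Newtonian potentials of $1_R\cc U$ and $\tr\si$. Since $\cc U$ is bounded in $L^1(R)$, the function $\vartheta$ is bounded in $W^{1,4/3}(R)$. Also $\cc(U-\vartheta\,{\rm Id})=0$ in $R$. By Saint-Venant's theorem, $U-\vartheta\,{\rm Id}=\sym\pl Z$ with $Z$ bounded in $W^{2,4/3}(R)\subset H^{3/2}(R)$. Hence
\[
\int U:\si=-\int Z\cdot\dv\si+\int_R\phi\,\cc U .
\]
The first term is bounded. The potential $\phi$ is bounded in $H^{1/2}_{\rm loc}\subset L^4_{\rm loc}$. The tensor $\si-\cof\pl^2\phi$ is trace-free and has divergence $\dv\si$, so it is bounded in $H^{-1/2}_{\rm loc}$. Contracting with $\Pi$ shows that $P\phi$ is bounded in $H^{-1/2}_{\rm loc}$. By Lemma \ref{sup}, $\kappa_+\phi$ is bounded on $R$. Since $\cc U$ is bounded in $L^{4/3}+\kappa_+L^1$, (\ref{pair}) follows.

{\bf Step 2.} By (\ref{est2}), the right hand side of (\ref{pair}) is at most $CN_{1/2+\delta}(\si)$. The Hahn--Banach theorem gives $z=W+w\n$ with
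\[
\sym\na z=U,\qquad\|W\|_{H^{3/2-\delta}}+\|w\|_{H^{1/2-\delta}}\le C .
\]
Put $y=S_\lam z$. All the assertions follow from (\ref{smooth}), except the bound for $PS_\lam w$.

By (\ref{gauss}) and $L^{4/3}\subset H^{-1/2}$, we have $Pw=f_1+\kappa_+f_2$, with $f_1$ bounded in $H^{-1/2-\delta}$ and $f_2$ bounded in $L^1$. Thus
\[
PS_\lam w=\big([P,S_\lam]w+S_\lam f_1\big)+[S_\lam,\kappa_+]f_2+\kappa_+S_\lam f_2 .
\]
The first bracket is $O(\lam^{3/2+\delta})$ in $H^1$, by (\ref{smooth}). Since $\kappa_+$ is Lipschitz, the kernels of $S_\lam$, $[S_\lam,\kappa_+]$ and $D[S_\lam,\kappa_+]$ are $O(\lam^2)$. They are supported within distance $C/\lam$ of the diagonal. Hence $\|[S_\lam,\kappa_+]f_2\|_{H^1}+\|S_\lam f_2\|_{L^2}\le C\lam$.
\end{proof}

\section{Solvability for Generic Surfaces}

In this section we perturb the embedding $r$ of the closed surface $M$. Let $\Sigma=\C\cap\{|\xi|=1\}$. Since $X$ commutes with dilations, it induces a field on $\Sigma$, also written $X$.

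\subsection{Local perturbations}

By Thom's transversality theorem, a residual set of embeddings satisfies the following.
\begin{itemize}
\item[(G1)] $\Pi\ne0$ everywhere, $d\kappa\ne0$ on $\{\kappa=0\}$, and the zeros of $X$ on $\Sigma$ are hyperbolic.
\item[(G2)] In $\{\kappa<0\}$, the geodesic curvature of either family of asymptotic curves never vanishes together with its first two derivatives along either family.
\end{itemize}
Condition (G1) is classical and open \cite{BGM,GGS}. It implies that $dp\ne0$ on $\C$, so $\Sigma$ is a closed surface. We orient $\Sigma$ as the boundary of $\{p\ge0\}$ in the unit cotangent bundle. The zeros of $X$ lie over the finitely many cusps of the Gauss map, where the asymptotic direction is tangent to $\{\kappa=0\}$. Elsewhere $X$ is transversal to the lift of that curve.

Each failure of (G2) has codimension three. Indeed, for a graph $f=x_1x_2+O(|x|^3)$, the three equations along the $x_1$ direction can be solved successively for $f_{111},f_{1111},f_{11111}$, or for $f_{222},f_{1222},f_{11222}$.

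The field $H_p$ preserves the Liouville measure $dx\,d\xi/dp$ on $\C$, which is homogeneous of degree zero. Hence $X$ preserves $d|\xi|\,d\Sigma$ for a smooth area form $d\Sigma$. This means that
\begin{equation}\label{div}
X\log|\xi|=-\dv_\Sigma X .
\end{equation}
At a zero of $X$ on $\Sigma$ this quantity is nonzero, because $H_p$ is radial and nonzero there.

Call $x\in M$ {\it regular} if $\kappa(x)<0$ and both asymptotic curves have nonzero curvature at $x$. Near an embedding with (G1) and (G2), {\it every nonconstant orbit in $\Sigma$ passes over regular points}. To see this, note that the only orbits over $\{\kappa=0\}$ are the hyperbolic zeros. So for some $\delta>0$, and for all nearby embeddings, every other orbit enters $\{\kappa<-\delta\}$. On $\{\kappa\le-\delta\}$ condition (G2) is open, and it makes the nonregular points isolated on each asymptotic arc.

The map $\xi\mapsto-\xi$ reverses $X$ and has no fixed point, so no orbit is its own antipode. If two orbits are neither equal nor antipodal, their projections meet only transversally in $\{\kappa<0\}$.

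Let $B=\{|x_1|,|x_2|<\ell\}$ be a square in asymptotic coordinates. It lifts to four flow boxes in $\Sigma$. Each has a {\it transition map} from its entrance side to its exit side.

\begin{lem}\label{push}
Let $x_0$ be regular and $k\in\mathbb N$. For every small square $B$ centred at $x_0$ there are smooth embeddings $r_u$, $0\le u\le u_0$, continuous in $u$ in the $C^k$ norm, with $r_0=r$ and $r_u=r$ outside $B$, and with the following property. In each of the four flow boxes, the image of every interior point of the entrance side moves strictly to the left of the flow as $u$ increases. The same holds with ``right'' in place of ``left''.
\end{lem}

We call such a family a {\it push}.

\begin{proof}
{\bf Step 1.} Write $M$ near $x_0$ as the graph of $f$ over its tangent plane, and replace $f$ by $f+\phi$ with $\phi$ supported in $\overline B$. Denote flat covariant derivatives of the plane by a semicolon. In the coordinates $(x_1,x_2)$ we have $f_{;11}=f_{;22}=0$ and $F=f_{;12}\ne0$. The first family of asymptotic curves solves
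\[
\frac{dx_2}{dx_1}=m_1+m_2+O(|\phi_{;ij}|^3),\qquad m_1=-\frac{\phi_{;11}}{2F},\qquad m_2=\frac{\phi_{;11}\phi_{;12}}{2F^2}.
\]
Its transition map is a $C^3$ function of $\phi\in C^6$. It has the expansion $\H(\phi)=x_2+\H_1\phi+\H_2\phi+O(\|\phi\|_{C^6}^3)$, where
\begin{equation}\label{H12}
\H_1\phi=\int m_1\,dx_1=\int(b\,\pl_2\phi+c\,\phi)\,dx_1,\qquad
\H_2\phi=\int\Big(m_2+\pl_2m_1\int_{-\ell}^{x_1}m_1\Big)dx_1 .
\end{equation}
Here $c$ is smooth, and $b=\Gamma_{11}^2/(2F)$ is nonzero at $x_0$ because $x_0$ is regular. The second family has symmetric formulas, with a coefficient $\tilde b\ne0$.

We shall make both transition maps increase. In the $(x_1,x_2)$ plane this turns the two families in opposite senses. The zeros of $p$ on a fibre circle belong alternately to the two families, so the projection $\Sigma\to M$ has opposite orientations on them. Hence in $\Sigma$ all four displacements are to the same side.

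{\bf Step 2.} Let $\chi(t)=\exp(-1/(1-t^2))$ for $|t|<1$, extended by zero, and
\[
\psi=-\ell^{-1}\chi(x_1/\ell)\chi(x_2/\ell)\,(x_2\sign b+x_1\sign\tilde b).
\]
At $x_2=\ell t$ we have $\H_1\psi=-\chi'(t)\big(t|b(x_0)|\int\chi+O(\ell)\big)+O(\chi(t))$. So for small $\ell$ there is $t_0<1$ such that $\H_1\psi\ge\chi(t)$ for $t_0\le|t|<1$. The same holds for the second family. Choose $a\in C_c^\infty(B)$ positive on $[-t_0\ell,t_0\ell]^2$, and $t_1\in(t_0,1)$ with $\supp a\subset(-t_1\ell,t_1\ell)^2$. With $N=k+20$, set
\[
\phi_\lam=\lam^{-N}a\cos\lam(x_1+x_2)+\lam^{7/2-2N}\psi,\qquad u=1/\lam .
\]

Insert $a\cos\lam(x_1+x_2)$ in (\ref{H12}) and integrate by parts in $x_1$. Then $\H_1$ is $O(\lam^{-\infty})$, and $\H_2$ has an asymptotic expansion in powers of $\lam$. Both statements may be differentiated in $\lam$. The two terms in the integrand of $\H_2$ have leading mean values $\lam^4a^2/(4F^2)$ and $-\lam^4a^2/(8F^2)$. The cubic remainder, and the quadratic terms containing $\psi$, contribute $O(\lam^{19-3N})$ to $\lam\pl_\lam\H$. Therefore
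\[
-\lam\pl_\lam\H(\phi_\lam)=(2N-4)\lam^{4-2N}\!\int\frac{a^2}{8F^2}\,dx_1+(2N-\tfrac72)\lam^{7/2-2N}\H_1\psi+O(\lam^{3-2N}).
\]
For large $\lam$ this is positive when $|t|\le t_0$ because of the first term, and when $t_0\le|t|\le t_1$ because of the second.

For $|t|\ge t_1$ the curve meets only the perturbation $\omega\psi$, where $\omega=\lam^{7/2-2N}$. It stays in the strip $|x_2/\ell-t|\le c_0(1-|t|)^3$, with $c_0$ small, where the derivatives of $\psi$ up to order six are $O(\chi(t)^{3/4})$. Thus $\pl_\omega\H(\omega\psi)=\H_1\psi+O(\omega\chi(t)^{3/2})>0$.

The second family is treated in the same way. Using $\cos\lam(x_1-x_2)$ and $-\psi$ reverses all the signs.
\end{proof}

\begin{lem}\label{KS}
Near an embedding with {\rm(G1)} and {\rm(G2)}, any closed orbit in $\Sigma$ can be made hyperbolic by an arbitrarily small perturbation. The embeddings whose closed orbits are all hyperbolic are residual there.
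\end{lem}

\begin{proof}
Choose a small square about a regular point, which the projected orbit crosses only once, along $x_2=0$. Take $\phi=(\omega_1x_2+\omega_2x_2^2)\chi(x_1/\ell)$, cut off away from $x_2=0$. For $\omega_1=0$ the orbit persists, and the derivative of the transition map along it is $\exp(2\omega_2\int b\chi\,dx_1)$. This proves the first assertion.

By (\ref{H12}), the derivative of the return map in $\omega_1$ is nonzero on a compact transversal segment about the orbit. This remains so for nearby embeddings. By Sard's theorem, an open and dense set of these have only hyperbolic fixed points in the segment. Countably many such neighbourhoods cover all pairs consisting of an embedding and a closed orbit, and the second assertion follows.
\end{proof}

\subsection{Density of $(T_+)$}

An orbit is {\it nontrivially recurrent} if it is neither a zero nor closed and lies in its own $\alpha$- or $\omega$-limit set. We use two standard facts about smooth fields with hyperbolic zeros on a closed connected oriented surface; see \cite[Ch.~4]{PM} and \cite[Ch.~2]{NZ}.
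\begin{itemize}
\item[(F1)] A limit set containing no nontrivially recurrent orbit is a zero, a closed orbit, or a cycle of saddle connections. In the last two cases a nonclosed orbit approaches it by spiralling on one side.
\item[(F2)] Through each point of a nontrivially recurrent orbit $\gamma$ passes a closed transversal, which can be taken in any neighbourhood of $\gamma$. If the field has zeros, then a stable and an unstable saddle separatrix accumulate on $\gamma$. If it has none, the flow is, up to a time change, the suspension of a minimal circle diffeomorphism.
\end{itemize}

\begin{pro}\label{dense}
For a dense set of smooth embeddings of $M$, every bicharacteristic has $|\xi(t)|\to\infty$ in at least one time direction.
\end{pro}

\begin{proof}
Let $\U$ be a small neighbourhood of an embedding with (G1) and (G2). All pushes below are taken inside $\U$, by choosing $k$ large and $u_0$ small.

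Call an unstable separatrix {\it captured} if it tends to a sink, or if it meets the interior of a compact transversal segment on which the return map is defined, is continuous, and takes values in the interior. In the second case it tends to a closed orbit. Define captured stable separatrices by reversing time. Being captured is an open condition, and so is the presence of a hyperbolic closed orbit in a given component of $\Sigma$. There are finitely many separatrices and components. After shrinking $\U$ about an embedding for which the largest number of these conditions hold, we may assume:
\begin{equation}\label{const}
\text{each of these conditions holds either everywhere or nowhere in }\U.
\end{equation}

{\bf Step 1.} {\it In $\U$, no uncaptured separatrix spirals to a closed orbit or to a cycle of connections.}

Suppose an unstable one does, say on the left. On a transversal $[0,\delta]$ with $0$ on the cycle, the return map satisfies $T(s)<s$ for $0<s\le\delta$. Apply a small left push at a regular point of the cycle. All displacements are to the left, so the new return map is defined on $[0,\delta]$, with $T_u(0)>0$ and $T_u(\delta)<\delta$. The separatrix still meets $(0,\delta)$, so it is captured. This contradicts (\ref{const}).

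{\bf Step 2.} {\it In $\U$, components without zeros have no nontrivial recurrence.}

Otherwise, by (F2), the return map to a global transversal is minimal. A push increases its lift everywhere weakly, and strictly on an interval. By minimality, some iterate increases strictly everywhere. The irrational rotation number therefore changes, and takes a rational value. The resulting closed orbit can be made hyperbolic by Lemma \ref{KS}, contradicting (\ref{const}).

{\bf Step 3.} {\it Let $r\in\U$ have the largest possible number of saddle connections. Then it has no nontrivially recurrent orbit.}

Let $\gamma$ be one. Choose $z\in\gamma$ over a regular point which is not on the projection of any connection. Take a square $B$ about that point which avoids these projections. All connections then survive a push in $B$. Take a closed transversal $\Gamma$ through $z$ which avoids the other three lifts of the point. Shrinking $B$ and sliding $\Gamma$ along the flow, we may assume that $\Gamma$ contains the entrance side of the box of $z$ and otherwise avoids the four boxes. Fix a left and a right push in $B$.

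By Step 2 and (F2), an unstable and a stable separatrix accumulate on $\gamma$. They are not captured. They cross the entrance side at points $z_1$ and $z_2$, which we take so close to its midpoint that their distance is less than the final displacement of either push there. Say $z_1$ is to the right of $z_2$, and use the left push.

As long as these crossings can be continued in $u$, the point $z_1(u)$ moves weakly to the left along $\Gamma$. Indeed, it is obtained by composing fixed orientation preserving holonomies with the monotone transition maps. Likewise $z_2(u)$, obtained in backward time, moves to the right, and by at least the displacement in its last passage through the box. If both continue up to $u_0$, they meet. This creates a new connection, which is impossible.

Suppose instead that $z_1(u)$, say, continues only on $[0,u_*)$ with $u_*\le u_0$. The arcs from the saddle to $z_1(u)$ vary continuously, and their lengths tend to infinity. They cross $\Gamma$ a constant number of times. For $u$ near $u_*$, the same is true for any closed transversal of the field at $u_*$ which is disjoint from $\Gamma$. So at $u_*$ the whole separatrix meets each of these transversals finitely often. By (F2), its $\omega$-limit set contains no nontrivially recurrent orbit. It is uncaptured by (\ref{const}). By (F1) and Step 1 it is a new connection, which is again impossible.

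{\bf Step 4.} {\it All separatrices are captured.}

For the embedding of Step 3, every uncaptured separatrix is a connection, by (F1) and Step 1. Suppose there is one. At its terminal saddle continue along the unstable separatrix on its left, and repeat. If we reach a captured separatrix, apply a small left push on the last connection. The broken connection follows the captured separatrix and is itself captured, contradicting (\ref{const}).

Otherwise we obtain a cycle of connections with a return map $T$ on a transversal $(0,\delta]$ on one side. Reversing time if necessary, we have $T(s)\le s$ for some arbitrarily small $s$. Push towards that side at a regular point of the cycle, in a square which avoids the projection of the orbit from $s$ to $T(s)$. Then $T_u$ maps $[0,s]$ into $(0,s]$. The separatrix which passed through $0$ now tends to a closed orbit. This contradicts (\ref{const}) or Step 1.

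{\bf Step 5.} By (\ref{const}), all separatrices are captured throughout $\U$. So there are no connections and, by (F2) and Step 2, no nontrivial recurrence. By Lemma \ref{KS}, choose $r\in\U$ with all closed orbits hyperbolic. An orbit which is neither a zero nor closed either tends to a sink or an attracting closed orbit, or is a stable separatrix. In the latter case it comes from a source or a repelling closed orbit. By (\ref{div}), $|\xi|\to\infty$ in the corresponding time direction. The same formula applies to the zeros and to the hyperbolic closed orbits, on which the mean divergence is nonzero.
\end{proof}

\subsection{Absence of self-stresses}

Where $M$ is the graph of $f$, the equations for a self-stress, regarded as a tensor density, are $\pl_i\si^{ij}=0$ and $\si^{ij}f_{ij}=0$. So locally
\begin{equation}\label{darboux}
\si=\cof\pl^2\phi,\qquad f_{22}\phi_{11}-2f_{12}\phi_{12}+f_{11}\phi_{22}=0 .
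\end{equation}
The characteristic set of this equation is $\C$.

\begin{pro}\label{nostress}
Among the embeddings satisfying $(T_+)$, those with $\mathcal S_+=0$ are open and dense.
\end{pro}

\begin{proof}
Openness was shown after Proposition \ref{apriori}. By upper semicontinuity, every nonempty open set contains one on which $\dim\mathcal S_+$ is constant. In it choose a real analytic embedding $r$ of $M$ satisfying (G1). Let $\si\in\mathcal S_+(r)$. We show that $\si=0$.

{\bf Step 1.} For tensor densities, the self-stress equations are $\pl_i(\si^{ij}\pl_jr)=0$. Let $\psi\in C^\infty(M,\R^3)$. By (\ref{est}), orthonormal bases of $\mathcal S_+(r+t\psi)$ converge in $C^\infty$ along a sequence $t\to0$. Since the dimension is constant, the limit is a basis of $\mathcal S_+(r)$. So there are $\si_t\in\mathcal S_+(r+t\psi)$ with $\si_t\to\si$. They satisfy $\pl_i(\si_t^{ij}\pl_jr)=-t\,\pl_i(\si_t^{ij}\pl_j\psi)$. Project $\si_t/t$ on the orthogonal complement of $\mathcal S_+(r)$ and apply (\ref{est2}) there. In the limit we obtain a smooth $\dot\si$, supported in $\cOm$, with
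\begin{equation}\label{dot}
\pl_i(\dot\si^{ij}\pl_jr)=-\pl_i(\si^{ij}\pl_j\psi),\qquad\|\dot\si\|_0\le CN_2(\dot\si),
\end{equation}
where $C$ does not depend on $\psi$. By linearity, $\psi$ may be complex.

{\bf Step 2.} Let $G$ be as in Lemma \ref{escape}, of degree one. Call $z\in\C$ {\it good} if its forward orbit leaves $\cOm$ or reaches $\{G>0\}$, and its backward orbit leaves $\cOm$ or reaches $\{G<0\}$. This is an open condition. A half-orbit of a good point that stays over $\cOm$ has $|\xi|\to\infty$.

If $z$ is not good, then $G$ is bounded on a half-orbit over $\cOm$. Since $XG\ge c|\xi|$, we get $\int|\xi|\,dt<\infty$, and so $|\xi|\to0$ on it. The invariant measure $d|\xi|\,d\Sigma$ gives $\{|\xi|<\delta\}$ mass $O(\delta)$. By Fatou's lemma, almost every point is good.

{\bf Step 3.} We claim that $\si=0$ on $\{\kappa<0\}$. In asymptotic coordinates $\si^{12}=0$. So if the claim fails, there are such coordinates and a good point $z_0=(x_0,dx_2)$ with $x_0\in\Om$ and $\si^{22}(x_0)\ne0$. Locally, the orbit of $z_0$ is $\{x_2={\rm const},\ \xi=dx_2\}$. Take points $z_+$ and $z_-$ on it, slightly after and before $z_0$. Choose small neighbourhoods $O_\pm$ of them, consisting of good points, with $\sup_{O_-}G<G(z_0)<\inf_{O_+}G$. Let $a\ge0$ be a bump function at $x_0$, with support so small that the same inequalities hold on $\Lambda=\{(x,dx_2):x\in\supp a\}$.

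Use $\psi=\lam^{-1}ae^{i\lam x_2}\n$ in (\ref{dot}), and let $u_\lam$ be the stress function of $\dot\si$. Then $\|\dv\dot\si\|_1=O(\lam)$ and $N_2(\dot\si)=O(\lam^2)$. By (\ref{tau}),
\begin{equation}\label{ulam}
\|u_\lam\|_2\le C\lam^2,\qquad\big\|Pu_\lam+\lam a\,\si(dx_2,dx_2)e^{i\lam x_2}\big\|_2\le C\lam^2 .
\end{equation}
Thus $u_\lam$ is bounded in $L^2$ at frequencies comparable to $\lam$. Along a subsequence it has a semiclassical defect measure $\nu$ on $T^*M\setminus0$, with $\int|\xi|^4d\nu<\infty$. This measure lies over $\cOm$, since $(\Delta-1)u_\lam=0$ elsewhere. By (\ref{ulam}), at these frequencies $\lam^{-2}Pu_\lam$ is $O(\lam^{-1})$, and it is $O(\lam^{-2})$ microlocally off $\Lambda$. So $\nu$ is supported in $\C$ and is $H_p$-invariant off $\Lambda$ \cite[Ch.~5]{Zw}. Equivalently, $|\xi|\nu$ is $X$-invariant there.

Since $G$ increases over $\cOm$, a forward orbit from $O_+\cap\supp\nu$ never meets $\Lambda$ and stays in $\supp\nu$. It therefore has $|\xi|\to\infty$. But $\int_{|\xi|>R}|\xi|\,d\nu\to0$ as $R\to\infty$, so Fatou's lemma gives $\nu(O_+)=0$. Similarly $\nu(O_-)=0$.

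Let $b>0$ solve the transport equation along the lines $x_2={\rm const}$, so that $P(be^{i\lam x_2})=O(1)$. Put $v_\lam=\chi_1(x_1)\chi_2(x_2)be^{i\lam x_2}$. Here the cutoffs equal $1$ on $\supp a$, and $(x,dx_2)\in O_+\cup O_-$ on the support of $\chi_1'\chi_2$. The term of order $\lam$ in $Pv_\lam$ contains the factor $\chi_1'\chi_2$. Hence $\lam^{-1}(u_\lam,Pv_\lam)\to0$. On the other hand, (\ref{ulam}) gives
\[
\lam^{-1}(Pu_\lam,v_\lam)\to-\int ab\,\si(dx_2,dx_2)\,dg\ne0 .
\]
This contradicts the symmetry of $P$ and proves the claim.

{\bf Step 4.} By (\ref{darboux}), $\si$ is analytic on each component of $\{\kappa>0\}$. If the component is $M$, then $\si=0$ because it vanishes outside $\cOm$. Otherwise its boundary contains a noncharacteristic arc of $\{\kappa=0\}$, and $\si$ vanishes on the other side of that arc. By Holmgren's theorem $\si$ vanishes near the arc, and hence on the component.
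\end{proof}

\begin{pro}\label{analytic}
If $\Om$ is nontrapping and $M$ is real analytic near $\cOm$, then $\mathcal S_-=0$.
\end{pro}

\begin{proof}
For a solution of an analytic linear equation with real principal symbol, the analytic wave front set lies in the characteristic set and is a union of bicharacteristics \cite{Ha}. Apply this to (\ref{darboux}). The analytic wave front set of a self-stress $\si$ consists of trapped bicharacteristics, hence of finitely many rays. So $\si$ is analytic off a finite set. As it vanishes outside $\cOm$, it is supported in that set. But a nonzero distribution supported at a point has the whole fibre in its wave front set. Thus $\si=0$.
\end{proof}

\section{Proofs of Main Results in Section 1}

\begin{proof}[\bf Proof of Theorem \ref{solv}]
Put $s=1-t$. By (\ref{est2}), $|\<U,\si\>|\le C\|U\|_{H^{t+1}(\Om)}N_s(\si)$ for $\si\in C_c^\infty(\Om)$. The Hahn--Banach theorem gives $W\in H^{t+1}(\Om)$ and $w\in H^t(\Om)$, with the required bound, such that $\<U,\si\>=-\<W,\dv\si\>+\<w,\<\Pi,\si\>\>$ for all such $\si$. This is (\ref{strain}).
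\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{match}]
Let $Z^t=H^{t+1}(\Om)\times H^t(\Om)$ be the space of pairs $(W,w)$. We know that $\V\subset Z^2$. Put $t=2m+2$, and let $\ell\in(Z^2)^*$ annihilate $\V\cap Z^t$.

Consider the $\si\in H^{-t-1}$ supported in $\cOm$ with $N_{1-t}(\si)<\infty$. By (\ref{est2}), the pairs $(-\dv\si,\<\Pi,\si\>)$ form a closed subspace of $(Z^t)^*$. Its annihilator lies in $\V\cap Z^t$. Hence $\ell=(-\dv\si,\<\Pi,\si\>)$ for one such $\si$. Since $\ell\in(Z^2)^*$, we have $N_{-1}(\si)<\infty$, and Proposition \ref{apriori} gives $\si\in H^{-3}$. For every $V\in\V$, (\ref{SV}) now yields
\[
\ell(V)=\lim_{\lam\to\infty}\ell(S_\lam V)=\lim_{\lam\to\infty}\<\si,\sym\na S_\lam V\>=0 .
\]
This proves the density.

For the matching we use the induction of \cite{HLP,Yao}. Put $y_1=V\in H^{2m+2}$, and for $2\le j\le m$ solve
\begin{equation}\label{Uj}
\sym\na y_j=U_j,\qquad U_j=-\frac12\sum_{i=1}^{j-1}\B(y_i,y_{j-i}).
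\end{equation}
Theorem \ref{solv} gives $y_j\in H^{2m+4-2j}\subset C^2(\cOm)$. Take $w_\e=\sum_{j=2}^m\e^{j-2}y_j$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{gen}]
Small perturbations of an embedding of $S$ extend to small perturbations of the embedding of $M$. Condition $(N)$, and (G1) over $\cOm$, are open and dense by transversality. By Lemma \ref{escape} and Propositions \ref{dense} and \ref{nostress}, the set $\mathcal G_0$ on which these conditions and $(a)$ hold is open and dense.

Let $\mathcal N\subset\mathcal G_0$ consist of the nontrapping embeddings. The set of trapped points of $\Sigma$ is upper semicontinuous with respect to the embedding. A hyperbolic zero has a neighbourhood containing no other complete orbit, uniformly for nearby fields. Hence $\mathcal N$ is open. The subset $\mathcal N_0\subset\mathcal N$ on which $\mathcal S_-=0$ is open. It is dense in $\mathcal N$ by Proposition \ref{analytic}. Take $\mathcal G=\mathcal N_0\cup(\mathcal G_0\setminus\overline{\mathcal N})$.
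\end{proof}

The passage to three dimensions uses the ansatz of \cite{LMP2}.

\begin{lem}\label{rec}
Let $V\in\V$. Suppose that $V_h\in C^2(\cOm,\R^3)$ satisfy $V_h\to V$ in $H^2$ and
\[
\e\|V_h\|_{C^1}+\e h\|V_h\|_{C^2}\to0,\qquad\Big\|\sym\na V_h+\frac\e2\B(V_h,V_h)\Big\|_{L^2}=o(h).
\]
Then $V$ has a recovery sequence.
\end{lem}

\begin{proof}
Let $v_h={\rm id}+\e V_h$, with unit normal $\n_h$. For a smooth field $d$ put
\[
u_h(x+t\n)=v_h+t\n_h+\tfrac12t^2\e d .
\]
Properties $(i)$ and $(ii)$ hold with $Q_h={\rm Id}$ and $c_h=0$. The normal $\n_h$ is a smooth function of $x$ and $\e\na V_h$, so $(\n_h-\n)/\e\to A\n$ in $H^1$. Thus $(\na\n_h-\na v_h\na\n)/\e\to K:=\na(A\n)-A\na\n$ in $L^2$.

Let $F_h=\na v_h+\n_h\otimes\n$. Then $F_h\to{\rm Id}$ uniformly, and $F_h^TF_h-{\rm Id}=o(\e h)$ in $L^2$. So $F_h=R_h({\rm Id}+o_{L^2}(\e h))$, where $R_h\in SO(3)$ tends uniformly to ${\rm Id}$. We compute
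\[
\na u_h=F_h+t(\na\n_h-\na v_h\na\n)({\rm Id}+t\na\n)^{-1}+t\e\,d\otimes\n+O(\e h^2).
\]
Hence $R_h^T\na u_h$ tends uniformly to ${\rm Id}$. It equals ${\rm Id}+t\e(K+d\otimes\n)$ up to an error which is $o(\e h)$ in mean square. Taylor's formula gives $h^{-\beta}E_h(u_h)\to\frac1{24}\int_\Om\mathcal Q_3(K+d\otimes\n)$. The infimum of this over smooth $d$ is $I(V)$, and a diagonal argument concludes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{upper} and \ref{main}]
Under $(b)$, choose $m$ with $\e^m=o(h)$. Lemma \ref{rec} applies to $V_h=V+\e w_\e$ from Theorem \ref{match}. The density statement, the continuity of $I$ and a diagonal argument then cover every $V\in\V$.

Now assume $(N)$, $(a)$ and $\beta>3$. Write $\e=h^{1/2+\theta}$ with $\theta>0$, and put $\mu=h^{-1/2-\theta/2}$, so that $\e\mu=h^{\theta/2}$. Choose in turn $m$, $\delta$ and the order $n$ of $S_\lam$ such that
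\[
(m-1)\theta\ge2,\qquad m\delta\le\tfrac16,\qquad(\tfrac13+m\delta)(\tfrac32+\delta)\le\tfrac12+\tfrac\theta2,\qquad n\delta\ge2 .
\]
For $1\le j\le m$ let $\lam_j=h^{-1/3-j\delta}$. Then
\[
\lam_j\le h^{-1/2},\qquad\lam_j^{3/2+\delta}\le\mu,\qquad\lam_j^{-3/2+\delta}\le h\mu .
\]

Let $V\in\V$ and $y_1=S_{\lam_1}V$. Since $W\in H^3$, (\ref{gauss}) gives $Pw\in H^1$. So $\|y_1\|_\X\le C$ by (\ref{smooth}). By (\ref{SV}), $\|\sym\na y_1\|_{L^2}=o(h)$. For $j\ge2$ define $U_j$ by the second formula in (\ref{Uj}), and let $y_j$ be the field that Proposition \ref{corr} gives for $U_j$ and $\lam_j$. By Propositions \ref{bil} and \ref{corr} and induction,
\[
\|U_j\|_\Y\le C\mu^{j-2},\qquad\|y_j\|_\X\le C\mu^{j-1},\qquad\|y_j\|_{C^l}\le C_l\lam_j^l\mu^{j-1}.
\]
The last bound gives $\|U_j\|_{H^n}\le C\lam_{j-1}^{n+2}\mu^{j-2}$. Hence
$\|U_j-S_{\lam_j}U_j\|_{L^2}\le Ch^{n\delta-1}\mu^{j-2}$, and therefore
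\[
\|\sym\na y_j-U_j\|_{L^2}\le Ch\mu^{j-1}.
\]

Put $V_h=\sum_{j=1}^m\e^{j-1}y_j$. Since $\e\mu\to0$, we have $V_h\to V$ in $H^2$ and $\|V_h\|_{C^l}\le Ch^{-l/2}$. Finally,
\[
\sym\na V_h+\frac\e2\B(V_h,V_h)=\sym\na y_1+\sum_{j=2}^m\e^{j-1}(\sym\na y_j-U_j)+\frac12\sum_{\substack{i,l\le m\\ i+l>m}}\e^{i+l-1}\B(y_i,y_l).
\]
In $L^2$ the three terms are $o(h)$, $O(h\e\mu)$ and $O(\e(\e\mu)^{m-1})=O(\e h)$. So Lemma \ref{rec} applies. This proves Theorem \ref{upper}. Theorem \ref{main} follows from it and Theorems \ref{gen} and \ref{lower}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
{\bf Step 1. The hypotheses.} In the polar coordinates $(\rho,\varphi)$ on $\Om_*$, the scalar equation in (\ref{darboux}) is
\begin{equation}\label{keld}
\rho(\rho-1)\phi_{\rho\rho}+\rho\phi_\rho+\phi_{\varphi\varphi}=0 .
\end{equation}
Condition $(N)$ is clear. The symbol $p$ is a nonvanishing multiple of $p_0=\rho(\rho-1)\xi_\rho^2+\xi_\varphi^2$. On $\C$ we have $H_{p_0}\xi_\rho=-(2\rho-1)\xi_\rho^2<0$. So $(T_+)$ holds, by Lemma \ref{escape}.

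A smooth self-stress is $\cof\pl^2\phi$ for some $\phi\in C^\infty(\R^2)$ which vanishes for $\rho\ge5/4$ and solves (\ref{keld}). Its Fourier coefficients in $\varphi$ solve ordinary differential equations with a regular singular point at $\rho=1$. They vanish for $\rho>1$, so they are flat at $\rho=1$, and hence vanish identically. Thus $(a)$ holds.

Direct differentiation shows that
\[
V=\rho(\rho-1)^2(-2\cos2\varphi\;e_\rho+\sin2\varphi\;e_\varphi)+(3\rho^2-2\rho)\cos2\varphi\;e_3
\]
belongs to $\V$. On $\rho=1$ we have $Ae_\rho=4\cos2\varphi\,e_3$ and $Ae_\varphi=-2\sin2\varphi\,e_3$.

{\bf Step 2. No concentration of energy.} Suppose $u_h$ is a recovery sequence for $V$ with $2<\beta\le3$, so that $\e\ge h^{1/2}$. We may take $Q_h={\rm Id}$. Put $\Om^\delta=\{|\rho-1|<\delta\}$. Apply Theorem \ref{lower} to the two components of $\Om_*\setminus\overline{\Om^{2\delta}}$. The new normalizing rotations are ${\rm Id}+O(\e)$. They change $V$ only by an infinitesimal rigid motion, which does not affect the integrand of $I$. Hence the part of $h^{-\beta}E_h(u_h)$ over $\Om^{2\delta}$ has upper limit at most $C\delta$.

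Let $v_h$ be the average of $u_h$ across the thickness. Applying the rigidity estimate of \cite{FJM1} on cells of size $h$, as in \cite{FJM2,LMP1}, gives $R_h\in H^1(\Om_*,SO(3))$ with the following property. If $Z_h=R_h\,dr-dv_h$, then the integral of $|Z_h|^2+h^2|\na R_h|^2$ over any set is at most $C$ times the energy over its $Ch$-neighbourhood. By $(ii)$, $A_h=(R_h-{\rm Id})/\e$ converges weakly to $A$ in $H^1$. We also get
\begin{equation}\label{noconc}
\limsup_{h\to0}\Big((\e h)^{-2}\|Z_h\|_{L^2(\Om^\delta)}^2+\|A_h\|^2_{H^1(\Om^\delta)}\Big)\le C\delta .
\end{equation}

{\bf Step 3. The obstruction.} Let $E_1=c\,e_\rho+s\,e_3$ be the unit tangent of the meridian and $E_2=e_\varphi$. Here $s=(\rho-1)c$ is odd about $\rho=1$. Put $\omega_h=\<(\pl_\varphi R_h)E_1,R_hE_2\>$. Since $R_h^T\pl R_h$ is skew,
\[
\omega_h=c\,\<\pl_\varphi Z_h(\pl_\rho)-\pl_\rho Z_h(\pl_\varphi),\,R_hE_2\>.
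\]
Let $\eta_h(\rho)$ be a nonnegative mollifier of width $h^{1/3}$, even about $\rho=1$. Integration by parts and (\ref{noconc}) give
\begin{equation}\label{om}
\iint\eta_h\omega_h\,d\rho\,d\varphi=o(\e h)\,h^{-1/2}=o(\e^2).
\end{equation}

Next, write $\omega_h$ in the form antisymmetric in $E_1,E_2$, insert $R_h={\rm Id}+\e A_h$, and integrate in $\varphi$. Using $\pl_\varphi E_1=cE_2$ and $\pl_\varphi E_2=-cE_1+s\n$, we find $\int\omega_h\,d\varphi=-\e s\,m_h+\e^2q_h$, where
\begin{align*}
m_h(\rho)&=\frac12\int\<(A_h-A_h^T)E_1,\n\>\,d\varphi,\\
q_h(\rho)&=\frac12\int\big(\<(\pl_\varphi A_h)E_1,A_hE_2\>-\<(\pl_\varphi A_h)E_2,A_hE_1\>\big)\,d\varphi .
\end{align*}
Since $\int\eta_hs\,d\rho=0$, (\ref{noconc}) gives
\[
\Big|\int\eta_hs\,m_h\,d\rho\Big|\le Ch^{1/2}\|m_h'\|_{L^2(\supp\eta_h)}=o(\e).
\]
With (\ref{om}), this shows that $\int\eta_hq_h\,d\rho\to0$.

On the other hand, $q_h$ converges in distributions to the function $q$ formed in the same way from $A$. Integration by parts in $\varphi$ gives $|q_h'|\le C\int(|A_h|^2+|\na A_h|^2)\,d\varphi$. By (\ref{noconc}), the oscillation of $q_h$ on $|\rho-1|<\delta$ has upper limit at most $C\delta$. Therefore $\int\eta_hq_h\,d\rho\to q(1)$. On $\rho=1$ we have $(\pl_\varphi A)e_\rho=-6\sin2\varphi\,e_3$ and $(\pl_\varphi A)e_\varphi=0$, so $q(1)=6\pi\neq0$. This contradiction completes the proof.
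\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BGM} T. Banchoff, T. Gaffney and C. McCrory, {\it Cusps of Gauss Mappings}, Pitman, 1982.

\bibitem{CY1} L.-B. Chen and P.-F. Yao, Strain tensors and matching property on degenerated hyperbolic surfaces, arXiv:2107.09269.

\bibitem{CY2} L.-B. Chen and P.-F. Yao, Strain tensors and matching property on surfaces with the Gauss curvature changing sign, arXiv:2111.15189.

\bibitem{Cl} R. A. Clark, On the theory of thin elastic toroidal shells, {\it J. Math. and Phys.} 29 (1950).

\bibitem{C} Y. Colin de Verdi\`ere, Spectral theory of pseudo-differential operators of degree 0 and application to forced linear waves, arXiv:1804.03367.

\bibitem{CS} Y. Colin de Verdi\`ere and L. Saint-Raymond, Attractors for two dimensional waves with homogeneous Hamiltonians of degree 0, arXiv:1801.05582.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, Fourier integral operators II, {\it Acta Math.} 128 (1972).

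\bibitem{DZ} S. Dyatlov and M. Zworski, Microlocal analysis of forced waves, {\it Pure Appl. Anal.} 1 (2019).

\bibitem{FJMM} G. Friesecke, R. James, M. G. Mora and S. M\"uller, Derivation of nonlinear bending theory for shells from three-dimensional nonlinear elasticity by Gamma-convergence, {\it C. R. Math. Acad. Sci. Paris} 336 (2003).

\bibitem{FJM1} G. Friesecke, R. James and S. M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three dimensional elasticity, {\it Comm. Pure Appl. Math.} 55 (2002).

\bibitem{FJM2} G. Friesecke, R. James and S. M\"uller, A hierarchy of plate models derived from nonlinear elasticity by Gamma-convergence, {\it Arch. Ration. Mech. Anal.} 180 (2006).

\bibitem{GGS} R. Garcia, C. Gutierrez and J. Sotomayor, Structural stability of asymptotic lines on surfaces immersed in $\R^3$, {\it Bull. Sci. Math.} 123 (1999).

\bibitem{Ha} N. Hanges, Propagation of analyticity along real bicharacteristics, {\it Duke Math. J.} 48 (1981).

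\bibitem{HLP} P. Hornung, M. Lewicka and M. R. Pakzad, Infinitesimal isometries on developable surfaces and asymptotic theories for thin developable shells, {\it J. Elasticity} 111 (2013).

\bibitem{LMP1} M. Lewicka, M. G. Mora and M. R. Pakzad, Shell theories arising as low energy $\Gamma$-limit of 3d nonlinear elasticity, {\it Ann. Sc. Norm. Super. Pisa Cl. Sci.} 9 (2010).

\bibitem{LMP2} M. Lewicka, M. G. Mora and M. R. Pakzad, The matching property of infinitesimal isometries on elliptic surfaces and elasticity of thin shells, {\it Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{LP} M. Lewicka and M. R. Pakzad, The infinite hierarchy of elastic shell models: some recent results and a conjecture, arXiv:0907.1585.

\bibitem{NZ} I. Nikolaev and E. Zhuzhoma, {\it Flows on 2-dimensional Manifolds}, Lecture Notes in Math. 1705, Springer, 1999.

\bibitem{PM} J. Palis and W. de Melo, {\it Geometric Theory of Dynamical Systems}, Springer, 1982.

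\bibitem{Pe} M. M. Peixoto, Structural stability on two-dimensional manifolds, {\it Topology} 1 (1962).

\bibitem{QY} Y. Qin and P.-F. Yao, The linearized Kirchhoff theory for plates with incompatible prestrain, arXiv:2006.13005.

\bibitem{Re} E. Rembs, Verbiegungen h\"oherer Ordnung und ebene Fl\"achenrinnen, {\it Math. Z.} 36 (1933).

\bibitem{Su} D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, {\it Invent. Math.} 36 (1976).

\bibitem{Yao} P.-F. Yao, Linear strain tensors on hyperbolic surfaces and asymptotic theories for thin shells, arXiv:1708.07202.

\bibitem{Zw} M. Zworski, {\it Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}
\end{document}
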